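\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\allowdisplaybreaks

\title{Global nonlinear elastic waves in an inhomogeneous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small disturbances of an inhomogeneous hyperelastic body filling $\R^3$ exist for all times and scatter, if the material at infinity satisfies the null condition. Otherwise they exist almost globally. The density and the Lam\'e moduli may be far from constant. We require that they converge at some power rate as $|x|\to\infty$ and that no ray is trapped. The proof rests on uniform resolvent bounds for the Lam\'e operator with variable coefficients, which also yield global smoothing and Strichartz estimates.
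\end{abstract}

\maketitle

\section{Introduction}

We study the motion of an elastic body which fills the whole space and whose material varies from point to point. Its displacement $u(t,x)\in\R^3$ obeys the equations of \emph{nonlinear elastodynamics}
\begin{equation}\label{eq:NL}
 \rho(x)\,\partial_t^2u=\dv\big(\partial_GW(x,\nabla u)\big),\qquad u(0)=U_0,\quad \partial_tu(0)=U_1,
\end{equation}
on $\R_t\times\R^3_x$. Here $\rho$ is the density. The stored energy $W(x,G)$ is smooth for $3\times3$ matrices $G$ in a fixed ball around $0$, and
\begin{equation}\label{eq:W}
 W(x,G)=\tfrac12\lambda(x)(\operatorname{tr}G)^2+\tfrac14\mu(x)|G+G^T|^2+O(|G|^3).
\end{equation}
So the linear response is \emph{isotropic}, while no symmetry is asked of the higher order terms. Linearizing at $u=0$ one finds the \emph{Lam\'e system}
\begin{equation}\label{eq:lin}
 Pu:=\partial_t^2u+Hu=F,\qquad H=\rho^{-1}L,\qquad
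 Lu=-\dv\big(\mu(\nabla u+\nabla u^T)\big)-\nabla(\lambda\nabla\cdot u).
\end{equation}
It carries pressure and shear waves, with speeds $c_1=\sqrt{(\lambda+2\mu)/\rho}$ and $c_2=\sqrt{\mu/\rho}$.

For a homogeneous material the theory of small solutions is classical. They may blow up \cite{John84}, but data of size $\epsilon$ live for a time $e^{c/\epsilon}$ \cite{John88,KS}. Sideris \cite{Sid96,Sid00} and Agemi \cite{Agemi} proved global existence under a \emph{null condition}. See \cite{Zha} for scattering and \cite{MTh} for a homogeneous body with an obstacle. These proofs use the invariance of $P$ under rotations and dilations, which an inhomogeneity destroys.

For wave equations with scalar principal part, local energy decay on non-trapping backgrounds is well understood \cite{BH,MST}, and it can replace the missing symmetries. We mention \cite{WY} for systems with several speeds and small metric perturbations of size $O(|x|^{-1-\delta})$, \cite{Yang} for time dependent media, and \cite{OS} for semilinear equations on long range backgrounds.

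Much less is available for \eqref{eq:NL}. The only global result for an inhomogeneous compressible body that we know of is due to Yin and Cui \cite{YC}, who allow a small perturbation of a constant density. The linear theory is incomplete as well. The uniform resolvent and Strichartz estimates in \cite{BFPRV,KKLS} concern constant Lam\'e moduli, and positive eigenvalues were excluded in \cite{Sini} for media of a special geometry. In this paper we treat large, long range variations of all the material parameters.

Our starting point is an idea of D'Ancona and Schnaubelt \cite{DS}. They use the divergence constraint to turn the isotropic Maxwell system into a non-selfadjoint wave system with diagonal principal part. Scalar Morawetz and Carleman estimates apply to that system, and the structure of the original one rules out resonances. The Lam\'e system has no constraint, but each of its two Helmholtz components has one.

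To see this, let $S^m$ be the smooth functions with $|\partial^\alpha f|\lesssim\bra x^{m-|\alpha|}$ for all $\alpha$, where $\bra x=(1+|x|^2)^{1/2}$. Write $\|f\|_\gamma=\|\bra x^\gamma f\|_{L^2}$ for the norm of $L^2_\gamma$, and $\|f\|=\|f\|_0$. Suppose that the coefficients differ from constants by elements of $S^{-\sigma}$. With $\theta=\nabla\cdot u$ and $\omega=\nabla\times u$ one computes
\begin{equation}\label{eq:H}
 Hu=-c_1^2\nabla\theta+c_2^2\,\nabla\times\omega
 -\rho^{-1}\big(\theta\nabla\lambda+\nabla\mu\times\omega+2(\nabla\mu\cdot\nabla)u\big).
\end{equation}
Thus $Hu=-\nabla(c_1^2\theta)+\nabla\times(c_2^2\omega)+m_0\nabla u$ with a tensor $m_0\in S^{-1-\sigma}$. The second summand is a Maxwell operator. Let $\Pi_1=\nabla\Delta^{-1}\dv$, $\Pi_2=I-\Pi_1$ and $u_a=\Pi_au$. The constraints $\nabla\times u_1=0$ and $\nabla\cdot u_2=0$ give $\nabla\theta=\Delta u_1$ and $\nabla\times\omega=-\Delta u_2$. Hence
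\begin{equation}\label{eq:diag}
 \Pi_aHu=-c_a^2\Delta u_a+B_a\nabla u,\qquad a=1,2,
\end{equation}
where $B_1\nabla u=\Pi_1(m_0\nabla u)-\theta\nabla c_1^2$ and $B_2\nabla u=\Pi_2(m_0\nabla u)+\nabla c_2^2\times\omega$. Smooth homogeneous Fourier multipliers of degree $0$ are bounded on $L^2_\gamma$ for $|\gamma|<3/2$, see \cite[Ch.~V]{Stein}. So the nonlocal coupling is of short range:
\begin{equation}\label{eq:B}
 \|B_a\nabla u\|_\gamma\lesssim\|\nabla u\|_{\gamma-1-\sigma},\qquad |\gamma|<\tfrac32 .
\end{equation}

We make the following assumptions, for some $\sigma>0$.
\begin{enumerate}
\item The functions $\rho$, $\mu$ and $3\lambda+2\mu$ have positive lower bounds, and $\rho-\rho_\infty$, $\lambda-\lambda_\infty$, $\mu-\mu_\infty$ belong to $S^{-\sigma}$ for suitable constants $\rho_\infty,\lambda_\infty,\mu_\infty$.
\item For $a=1,2$ and each $R$ there is $T_R$ such that every unit speed geodesic of $c_a^{-2}dx^2$ starting in $B_R=\{|x|\le R\}$ stays outside $B_R$ for $|t|\ge T_R$.
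\item There is a smooth $W_\infty(G)$ such that all $G$-derivatives of $W-W_\infty$ belong to $S^{-\sigma}$, uniformly in $G$.
\end{enumerate}
We say that the \emph{null condition} holds if
\begin{equation}\label{eq:null}
 \frac{d^3}{d\tau^3}W_\infty(\tau\,\eta\otimes\xi)\Big|_{\tau=0}=0
 \qquad\text{whenever }\eta\parallel\xi\text{ or }\eta\perp\xi .
\end{equation}
Our main result reads as follows, with $\partial=(\partial_t,\nabla)$.

\begin{theorem}\label{thm:NL}
Assume (1), (2) and (3). There are $\epsilon_0,c,C>0$ such that the following holds for all $U_0,U_1\in C_c^\infty(\R^3;\R^3)$ with
\[
 \epsilon:=\sum_{|\beta|\le32}\big\|\partial_x^\beta(\nabla U_0,U_1)\big\|_{|\beta|}\le\epsilon_0 .
\]
\begin{itemize}
\item[(i)] Problem \eqref{eq:NL} has a unique smooth solution for $0\le t\le e^{c/\epsilon}$.
\item[(ii)] Under the null condition the solution exists for all $t\ge0$, and
\[
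 \|\partial u(t)\|_{H^{23}}+(1+t)\|\partial u(t)\|_{L^\infty}\le C\epsilon .
\]
Moreover, $\|\partial(u-u_+)(t)\|\to0$ as $t\to\infty$ for a finite energy solution $u_+$ of $Pu_+=0$.
\end{itemize}
\end{theorem}

It is based on the next theorem about the linear system.

\begin{theorem}\label{thm:lin}
Under assumption (1), the operator $H$ in $L^2(\rho\,dx)$ has purely absolutely continuous spectrum. If also (2) holds and $s>1/2$, then the solutions of \eqref{eq:lin} satisfy
\begin{equation}\label{eq:LED}
 \|\partial u\|_{L^\infty L^2}+\|\partial u\|_{L^2L^2_{-s}}+\big\||D|^{-\frac2p}\partial u\big\|_{L^pL^q}
 \lesssim\|\partial u(0)\|+\|F\|_{L^1L^2+L^2L^2_s}
\end{equation}
globally in time, for all $\frac1p+\frac1q=\frac12$ with $2\le q<\infty$.
\end{theorem}

Some comments are in order. We impose no smallness, symmetry or spectral hypothesis on the medium, and $\sigma$ can be arbitrarily small. The non-trapping condition (2) holds for instance if $x\cdot\nabla c_a\le(1-\delta)c_a$ for some $\delta>0$. The null condition concerns only the limit material, so the body may be genuinely nonlinear at every point. For isotropic $W_\infty$ the case $\eta\perp\xi$ is automatic, and \eqref{eq:null} is the condition of Sideris and Agemi. It cannot simply be dropped, by \cite{John84}. The constants do not depend on the support of the data. We have not tried to minimize the number of derivatives.

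Theorem \ref{thm:NL} is proved at the end of the paper. The linear part follows the plan of \cite{DS}: we bound the resolvent by Morawetz, Carleman and compactness arguments, and then use Plancherel's theorem. Section \ref{sec:low} excludes a resonance at zero. In Section \ref{sec:MC} we apply the multiplier of \cite{Ster} to \eqref{eq:diag} and obtain a single tail estimate valid at all frequencies. Nonzero resonances are excluded by means of the local diagonal system for $(u,\theta,\omega)$, which is familiar from unique continuation \cite{AITY}. Its coupling does not decay, and we compensate for this by giving $u$ and $(\theta,\omega)$ different Carleman weights. High frequencies are handled in Section \ref{sec:res} by Burq's semiclassical contradiction argument \cite{Burq}.

The nonlinear part uses the weighted inequalities of \cite{KS} and the two energy levels of \cite{Sid00}. We control commutators by local energy decay, as in \cite{KSS,MS}. From \cite{OS} we take the use of vector fields adapted to an optical function, each counted as three derivatives. The additional difficulty here is that there are two distorted cones, and that the polarizations on them are distorted too. In Section \ref{sec:vf} we construct matrix valued fields which respect both cones and both polarizations.

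\section{Low frequencies}\label{sec:low}

We assume (1) throughout. Decreasing $\sigma$, we may suppose that it is irrational and smaller than $1/4$. We put
\[
 s=\tfrac12+\tfrac\sigma4,\qquad r=|x|,\qquad\widehat x=x/r .
\]
Since $\sigma$ can be taken as small as we like, it suffices to prove \eqref{eq:LED} for this $s$.

Korn's inequality gives $(Lu,u)\eqsim\|\nabla u\|^2$ on $\dot H^1$. The operator $H$ with domain $H^2$ is selfadjoint and non negative in $L^2(\rho\,dx)$. Also, $c_1^2\ge\frac43c_2^2$. Applying the interior elliptic estimate on unit balls to $w$ minus its mean, and summing, we get
\begin{equation}\label{eq:ell}
 \|\nabla^pw\|_\gamma\lesssim\|\nabla w\|_\gamma+\sum_{i\le p-2}\|\nabla^iHw\|_\gamma,\qquad p\ge2,\ \gamma\in\R .
\end{equation}

\begin{proposition}\label{pro:zero}
If $Lu=0$ and $\nabla u\in L^2_{-\gamma}$ for some $\gamma\in[0,3/2)$, then $u$ is constant.
\end{proposition}

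\begin{proof}
Let $L_\infty$ be the operator with the limit coefficients. Then $L_\infty u=\dv(m\nabla u)$ with $m\in S^{-\sigma}$. The multiplier $\nabla L_\infty^{-1}\dv$ has degree $0$, so that $G=\nabla L_\infty^{-1}\dv(m\nabla u)$ belongs to $L^2_{\sigma-\gamma}$. The columns of $\nabla u-G$ are annihilated by $L_\infty$, and hence they are polynomials. They vanish because they lie in $L^2_{-\gamma}$. Thus $\nabla u\in L^2_{\sigma-\gamma}$. After finitely many steps we reach $\nabla u\in L^2$, and Korn's inequality gives $\nabla u=0$.
\end{proof}

\begin{corollary}\label{cor:H2}
We have $\|\nabla^2w\|\lesssim\|Hw\|$ for $w\in H^2$.
\end{corollary}

\begin{proof}
By \eqref{eq:diag} and \eqref{eq:B}, $\|\nabla^2w\|\lesssim\|Hw\|+\|\nabla w\|_{-1-\sigma}$. Suppose that $\|\nabla^2w_n\|=1$ and $Hw_n\to0$. Hardy's inequality bounds $\nabla w_n$ in $L^2_{-1}$. By local compactness, a subsequence converges in $L^2_{-1-\sigma}$ to a gradient $\nabla w$. Then $\nabla w\ne0$ and $Lw=0$, against Proposition \ref{pro:zero}.
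\end{proof}

\section{Morawetz and Carleman estimates}\label{sec:MC}

This section uses one radial identity, cf.\ \cite[Section 3.2]{DS}. Let $(\Delta+\kappa)v=g$ with a real function $\kappa$. Take real functions $m(r)$ and $\phi(r)$, and denote $\partial_r$ by a prime. Set $w=re^\phi v$ and $Q=\kappa+\phi'^2-\phi''$. Then $w''-2\phi'w'+r^{-2}\Delta_{\mathbb S^2}w+Qw=re^\phi g$. So the function
\[
 \mathcal F(r)=\int_{\mathbb S^2}\big(|w'|^2-r^{-2}|\nabla_{\mathbb S^2}w|^2+Q|w|^2\big)dS
\]
satisfies
\begin{equation}\label{eq:id}
 (m\mathcal F)'=\int_{\mathbb S^2}\Big((m'+4m\phi')|w'|^2+\Big(\frac{2m}r-m'\Big)\frac{|\nabla_{\mathbb S^2}w|^2}{r^2}
 +(mQ)'|w|^2+2m\Re(re^\phi g\,\overline{w'})\Big)dS .
\end{equation}
Below we always have $\kappa=k^2c_a^{-2}$ with $k>0$, so that $|\kappa'|\lesssim k^2\bra x^{-1-\sigma}$.

\subsection{Morawetz estimate}

Let $\Im z>0$, $u\in H^2$ and $(H-z^2)u=f=f_1+f_2$. We define
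\begin{gather*}
 \mathbf e=\sum_{a=1}^2\big(|\nabla u_a|^2+|z|^2|u_a|^2+r^{-2}|u_a|^2\big),\\
 N^2=\int(\bra x^{-2s}+\Im z)\,\mathbf e\,dx,\qquad
 \Phi=\|f_1\|_s+(\Im z)^{-1/2}\|f_2\| .
\end{gather*}

\begin{proposition}\label{pro:mor}
Uniformly in $\Im z>0$ and $R\ge1$ we have
\begin{equation}\label{eq:mor}
 \Im z\int\mathbf e\,dx\lesssim\Phi N,\qquad
 \frac1R\int_{B_R}\mathbf e\,dx\lesssim\Phi N+R^{-\sigma/2}N^2 .
\end{equation}
\end{proposition}

\begin{proof}
1) We multiply $(L-z^2\rho)u=\rho f$ by $\overline{zu}$, integrate and take imaginary parts. It follows that
\[
 \Im z\,\big((Lu,u)+|z|^2\|\rho^{1/2}u\|^2\big)\lesssim\int|f||zu|\,dx\lesssim\Phi N .
\]
By the inequalities of Korn and Hardy, the left side is comparable to $\Im z\int\mathbf e$.

2) Let $k=|z|$ and $v=u_a$. By \eqref{eq:diag}, we have $(\Delta+\kappa)v=g$ with
\[
 c_a^2g=B_a\nabla u-\Pi_af+(k^2-z^2)v,\qquad |k^2-z^2|=2k\,\Im z .
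\]
We use \eqref{eq:id} with $\phi=0$ and $m=r/(R+r)$. Then $2m/r-m'\ge m'>0$, and $m'\ge1/(4R)$ for $r\le R$. There are no boundary terms for $v\in C_c^\infty$, and the integrated identity extends to $H^2$ by density. Since $w=rv$ vanishes at $r=0$, Hardy's inequality gives $\int_0^R|w/r|^2dr\le4\int_0^R|w'|^2dr$. We thus obtain
\[
 \frac1R\int_{B_R}\Big(|\nabla v|^2+k^2|v|^2+\frac{|v|^2}{r^2}\Big)dx
 \lesssim\int m\Big(\bra x^{-1-\sigma}k^2|v|^2+|g|\Big(|\nabla v|+\frac{|v|}r\Big)\Big)dx .
\]
Note that $m\le\min\{1,(r/R)^{\sigma/2}\}$ and $2s=1+\sigma/2$. So the first term on the right is $O(R^{-\sigma/2}N^2)$. The same bound holds for the contribution of $B_a\nabla u$, since $\|B_a\nabla u\|_{s+\sigma/2}\lesssim\|\nabla u\|_{-s}$ by \eqref{eq:B}. The term $\Pi_af$ contributes $O(\Phi N)$. Finally, $(k^2-z^2)v$ contributes $O(\Im z\int\mathbf e)$, which was estimated in step 1).
\end{proof}

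\subsection{Carleman estimate}

We now fix $k>0$ and put $\gamma_0=-\frac12+\frac\sigma8$. The first lemma is a version of Agmon's bootstrap for long range potentials, cf.\ \cite[Section 30.2]{Hor}.

\begin{lemma}\label{lem:boot}
Let $v$ be smooth with $v,\nabla v\in L^2_{\gamma_0}$. If $g=(\Delta+\kappa)v\in L^2_{\gamma+1}$ for some $\gamma\ge\gamma_0$, then $v,\nabla v\in L^2_\gamma$.
\end{lemma}

\begin{proof}
In \eqref{eq:id} take $m=r^\beta$ with $\beta=2\gamma_0+1=\sigma/4$, and $\phi=(\gamma-\gamma_0)\log\frac r{1+\eta r}$ with $0<\eta\le1$. Then $\phi'\ge0$, and $|\phi^{(j)}|\lesssim r^{-j}$ for $j\geq1$ uniformly in $\eta$. So there is $r_1$, independent of $\eta$, such that the first three coefficients in \eqref{eq:id} are $\gtrsim r^{\beta-1}$ for $r\ge r_1$.

For fixed $\eta$ the weight $e^\phi$ is bounded. The hypothesis then gives $\int^\infty|m\mathcal F|\,dr/r<\infty$, so that $m\mathcal F\to0$ along a sequence of radii. Integration and the Cauchy--Schwarz inequality yield
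\[
 \int_{r\ge r_1}r^{\beta-1}e^{2\phi}(|v|^2+|\nabla v|^2)\,dx\le C+C\int_{r\ge r_1}r^{\beta+1}e^{2\phi}|g|^2dx,
\]
with $C$ independent of $\eta$. It remains to let $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem:carl}
Let $\psi(r)=\log r+r^{-\sigma}/\sigma$ and $\ell\in[0,2]$. There are $r_0>1$ and $\tau_0$ such that
\[
 \big\|r^{\frac{1-\sigma}2-\ell}e^{\tau\psi}(|v|+|\nabla v|)\big\|
 \lesssim\tau^{-1/2}\big\|r^{\frac32-\ell}e^{\tau\psi}(\Delta+\kappa)v\big\|
\]
for all $\tau\ge\tau_0$ and all Schwartz functions $v$ supported in $r\ge r_0$.
\end{lemma}

\begin{proof}
Write $p=r^{-\sigma}$. We choose $m=r^2(1+p)$ and $\phi=\tau\psi-\ell\log r$, and we fix $r_0$ so that $p\le1/2$ and $(m\kappa)'\gtrsim r$ for $r\ge r_0$. We have $r\phi'=\tau(1-p)-\ell\eqsim\tau$ for large $\tau$. Hence
\[
 m'+4m\phi'\gtrsim\tau r,\qquad 2m/r-m'=\sigma r^{1-\sigma}.
\]
Moreover, $m(\phi'^2-\phi'')$ equals $\tau^2(1+p)(1-p)^2$ plus a polynomial in $p$ with coefficients $O(\tau)$. The derivative of $(1+p)(1-p)^2$ is $-(1-p)(1+3p)\le-1/2$. Therefore $(mQ)'\gtrsim r+\tau^2r^{-1-\sigma}$. Integrating \eqref{eq:id}, we get
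\[
 \iint\Big(\tau r|w'|^2+r^{1-\sigma}\frac{|\nabla_{\mathbb S^2}w|^2}{r^2}+(r+\tau^2r^{-1-\sigma})|w|^2\Big)dS\,dr
 \lesssim\frac1\tau\int r^3e^{2\phi}|g|^2dx .
\]
Since $re^\phi v'=w'-(\phi'+1/r)w$, the assertion follows.
\end{proof}

\begin{proposition}\label{pro:rellich}
Let $k>0$. If $Hu=k^2u$ and $u\in L^2_{\gamma_0}$, then $u=0$.
\end{proposition}

\begin{proof}
1) By interior regularity, if $u$ belongs to some $L^2_\gamma$, then so do all its derivatives. Let $\Psi=(\theta,\omega)$. We take the divergence and the curl of \eqref{eq:H}. For a vector field $b$, the divergence and curl of $(b\cdot\nabla)u$ are $b\cdot\nabla\theta$ and $(b\cdot\nabla)\omega$ up to $O(|\nabla b||\nabla u|)$. Hence
\begin{equation}\label{eq:Psi}
 |(\Delta+k^2c_1^{-2})\theta|+|(\Delta+k^2c_2^{-2})\omega|
 \lesssim\bra x^{-1-\sigma}|\nabla\Psi|+\bra x^{-2-\sigma}|\nabla u| .
\end{equation}
From \eqref{eq:H} and $\Delta u=\nabla\theta-\nabla\times\omega$ we also read off
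\begin{equation}\label{eq:u}
 |u|+|(\Delta+k^2c_2^{-2})u|\lesssim|\nabla\Psi|+\bra x^{-1-\sigma}|\nabla u| .
\end{equation}
Suppose that $u\in L^2_\gamma$ with $\gamma\ge\gamma_0$. Then \eqref{eq:Psi} and Lemma \ref{lem:boot} give $\nabla\Psi\in L^2_{\gamma+\sigma}$, and \eqref{eq:u} gives $u\in L^2_{\gamma+\sigma}$. By iteration, $u$ is a Schwartz function.

2) Let $\chi$ be a smooth cutoff with $\chi=0$ for $r\le r_0$ and $\chi=1$ for $r\ge2r_0$. We apply Lemma \ref{lem:carl} to $\chi\Psi$ with $\ell=0$, and to $\chi u$ with $\ell=1+\sigma/2$. The two left sides add up to
\[
 I=\big\|r^{\frac{1-\sigma}2}e^{\tau\psi}(|\chi\Psi|+|\nabla(\chi\Psi)|)\big\|
 +\big\|r^{-\frac12-\sigma}e^{\tau\psi}(|\chi u|+|\nabla(\chi u)|)\big\| .
\]
The right side of \eqref{eq:Psi} is multiplied by $r^{3/2}$, and that of \eqref{eq:u} by $r^{(1-\sigma)/2}$. In both cases $\nabla\Psi$ and $\nabla u$ receive weights no larger than those in $I$. As $\psi$ is increasing for $r>1$, we obtain $I\le C\tau^{-1/2}I+Ce^{\tau\psi(2r_0)}$. Letting $\tau\to\infty$ shows that $u=0$ for $r>2r_0$.

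3) By \eqref{eq:Psi} and \eqref{eq:u}, the vector $U=(u,\Psi)$ satisfies $|\Delta U|\lesssim|U|+|\nabla U|$. A solution of such a system of inequalities which vanishes on an open set is zero \cite{Aro}.
\end{proof}

\section{The complete resolvent estimate}\label{sec:res}

\begin{proposition}\label{pro:res}
In the notation of Proposition \ref{pro:mor}, we have $N\lesssim\Phi$ uniformly for $z$ in bounded subsets of $\{\Im z>0\}$. If (2) holds, the estimate is uniform in the whole half plane.
\end{proposition}

\begin{proof}
1) Otherwise there are $z_n,u_n,f_n$ with $N_n=1$ and $\Phi_n\to0$. By \eqref{eq:mor} we have $\Im z_n\int\mathbf e_n\to0$, and hence $\int\bra x^{-2s}\mathbf e_n\to1$. It follows that $\Im z_n\to0$, and then that $f_n\to0$ in $L^2$. Estimate \eqref{eq:mor} further gives
\begin{equation}\label{eq:tail}
 \limsup_n\int_{B_R}\mathbf e_n\,dx\lesssim R^{1-\sigma/2},\qquad R\ge1 .
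\end{equation}
Summing \eqref{eq:mor} over dyadic radii, we also get $\int_{r\ge R}\bra x^{-2s}\mathbf e_n\lesssim R^{-\sigma/2}$ uniformly in $n$. So for some $R_0$ and all large $n$,
\begin{equation}\label{eq:mass}
 \int_{B_{R_0}}\mathbf e_n\,dx\ge\tfrac12 .
\end{equation}
We pass to subsequences without further notice.

2) Let $z_n\to z\in\R$. By \eqref{eq:diag} and \eqref{eq:B}, the components $u_{n,a}$ are bounded in $H^2_{loc}$. So they converge in $H^1_{loc}$ to fields $u_a$ with $\nabla\times u_1=0$ and $\nabla\cdot u_2=0$. By \eqref{eq:mass} and Hardy's inequality, $u_1$ and $u_2$ are not both zero. The sum $u=u_1+u_2$ solves $Hu=z^2u$, and the bound \eqref{eq:tail} passes to the limit.

If $z\ne0$, this bound gives $u\in L^2_{\gamma_0}$, and $u=0$ by Proposition \ref{pro:rellich}. If $z=0$, then $u$ is constant by Proposition \ref{pro:zero}, and $\int_{B_R}r^{-2}|u|^2=o(R)$ forces $u=0$. In both cases $u_1=-u_2$ is harmonic with $\int_{B_R}|u_1|^2=o(R^3)$. Hence $u_1=u_2=0$, a contradiction.

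3) Let $h=h_n=1/|z_n|\to0$ and assume (2). Put $v_n=u_n/h$. Its components $v_{n,a}$ and $h\nabla v_{n,a}$ are bounded in $L^2_{loc}$. Since $|h^2z_n^2-1|=2h\,\Im z_n$, we have in $L^2_{loc}$
\begin{equation}\label{eq:semi}
 (h^2L-\rho)v_n=o(h),\qquad (h^2c_a^2\Delta+1)v_{n,a}=O(h).
\end{equation}
Let $\mathfrak m_a$ be a matrix valued semiclassical measure of $v_{n,a}$, see \cite{GMMP}, and let $\nu_a$ be its trace. By \eqref{eq:semi}, $\mathfrak m_a$ is supported in $\Sigma_a=\{p_a=1\}$, where $p_a=c_a^2|\xi|^2$. The sets $\Sigma_1$ and $\Sigma_2$ are disjoint, so that $v_n$ has the measure $\mathfrak m_1+\mathfrak m_2$.

The principal symbol of $h^2L-\rho$ is $\Lambda=\rho\sum_a(p_a-1)\Pi_a(\xi)$. The first relation in \eqref{eq:semi} yields $\Lambda\mathfrak m_a=0$, and thus $\mathfrak m_a=\Pi_a\mathfrak m_a\Pi_a$. We next commute the symmetric operator $h^2L-\rho$ with the quantization of a \emph{scalar} symbol $\chi\in C_c^\infty(T^*\R^3)$. Lower order terms do not contribute, and \eqref{eq:semi} gives
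\[
 \int\operatorname{tr}\big(\{\Lambda,\chi\}\,d(\mathfrak m_1+\mathfrak m_2)\big)=0 .
\]
As $\Pi_a(d\Pi_{a'})\Pi_a=0$ for $a'=1,2$, we have $\Pi_a\{\Lambda,\chi\}\Pi_a=\rho\{p_a,\chi\}\Pi_a$ on $\Sigma_a$. Therefore $\tilde\nu_a=\rho\nu_a$ is invariant under the Hamiltonian flow of $p_a$.

By (2), the time which an orbit in $\Sigma_a$ spends over $B_R$ is bounded by a constant $C_R$. Invariance and \eqref{eq:tail} now imply
\[
 T\,\tilde\nu_a(|x|\le R)\le C_R\,\tilde\nu_a(|x|\le R+CT)\lesssim_R T^{1-\sigma/2},\qquad T\ge1 .
\]
So $\nu_a=0$. Since $h\nabla v_{n,a}$ is locally bounded, we infer $v_{n,a}\to0$ in $L^2_{loc}$. Then also $h\nabla v_{n,a}\to0$ locally, by \eqref{eq:semi}. This contradicts \eqref{eq:mass}.
\end{proof}

\section{Smoothing and Strichartz estimates}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
1) By Proposition \ref{pro:res}, the operators $\bra x^{-s}(H-z^2)^{-1}\bra x^{-s}$ remain bounded as $z^2$ approaches a compact subset of $(0,\infty)$. So the spectrum is absolutely continuous on $(0,\infty)$ by Stone's formula. Korn's inequality excludes the eigenvalue $0$.

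2) Assume (2). By time reversal it is enough to consider $t\ge0$. Let $Pu=F_1+F_2$, where $u$ vanishes for large negative times and the $F_i$ have compact support in time. For $\Im z=1/T$, the transform $\widehat u(z)=\int e^{itz}u\,dt$ solves $(H-z^2)\widehat u=\widehat F_1+\widehat F_2$. Proposition \ref{pro:res} and Plancherel's theorem give
\begin{equation}\label{eq:pl}
 \|e^{-t/T}\partial u\|_{L^2L^2_{-s}}\lesssim\|e^{-t/T}F_1\|_{L^2L^2_s}+T^{1/2}\|e^{-t/T}F_2\|_{L^2L^2}.
\end{equation}
Taking $F_2=0$ and $T\to\infty$, we obtain the smoothing estimate for zero data and $F\in L^2L^2_s$. The energy identity then bounds $\|\partial u\|_{L^\infty L^2}^2$ by $\|F\|_{L^2L^2_s}\|\partial_tu\|_{L^2L^2_{-s}}\lesssim\|F\|^2_{L^2L^2_s}$.

Next let $Pu=0$ with data in $H^2\times H^1$. We apply \eqref{eq:pl} to $\chi(t/T)u$, where $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Here $F_1=0$ and $F_2=2T^{-1}\chi'\partial_tu+T^{-2}\chi''u$. By conservation of energy the right side is $\lesssim\|\partial u(0)\|+T^{-1}\|u(0)\|$, and we let $T\to\infty$. Density and Duhamel's formula complete the bound of the first two terms in \eqref{eq:LED}.

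3) The preceding arguments apply also to the scalar operator $-c_a^2\Delta$ in $L^2(c_a^{-2}dx)$, with one component and no coupling. So the same two bounds hold for $P_a=\partial_t^2-c_a^2\Delta$. We recall a special case of \cite[Proposition 6.2]{DS}, which is based on \cite{MT}. If $c_a>0$ differs from a positive constant by an element of $S^{-\sigma}$, then for some $R$ all solutions of $P_av=0$ satisfy
\[
 \big\||D|^{-\frac2p}\partial v\big\|_{L^pL^q}\lesssim\|\partial v(0)\|+\|\partial v\|_{L^2L^2(B_R)} .
\]
We already know that the last term is $\lesssim\|\partial v(0)\|$. Sources in $L^1L^2$ are included by Duhamel's formula. Sources in $L^2L^2_s$ are included by the energy bound and the Christ--Kiselev lemma \cite{CK}, since $p>2$.

Finally, $P_au_a=\Pi_aF-B_a\nabla u$ by \eqref{eq:diag}, and $\|B_a\nabla u\|_{L^2L^2_s}\lesssim\|\nabla u\|_{L^2L^2_{-s}}$ by \eqref{eq:B}. The scalar estimate and step 2) give \eqref{eq:LED}.
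\end{proof}

\section{Commuting vector fields}\label{sec:vf}

From now on $t\ge1$. Let $\bar c_a=\lim_{r\to\infty}c_a$, and put
\[
 d=\tfrac14\min\{\bar c_2,\bar c_1-\bar c_2\},\qquad \mathcal Z=\{\bar c_2t/2\le r\le2\bar c_1t\}.
\]
We enlarge $S^m$ to the functions $f(t,x)$ with $|\partial^\beta f|\lesssim\bra x^{m-|\beta|}$ for which $\partial_tf$ is supported in $\mathcal Z$. This class is preserved by $t\partial_t$.

\subsection{Construction of the fields}

On $r\ge1$ there are functions $\varphi_a(x)$ with
\begin{equation}\label{eq:eik}
 \varphi_a-r/\bar c_a\in S^{1-\sigma},\qquad c_a^2|\nabla\varphi_a|^2-1\in S^{-1-\sigma}.
\end{equation}
Indeed, start from $\varphi=r/\bar c_a$. Suppose that $e=|\nabla\varphi|^2-c_a^{-2}\in S^{-j\sigma}$. Subtract from $\varphi$ the function $\frac{\bar c_a}2\int_{r_*}^re(r'\widehat x)\,dr'\in S^{1-j\sigma}$, where $r_*=1$ if $j\sigma<1$ and $r_*=\infty$ if $j\sigma>1$. The new error lies in $S^{-(j+1)\sigma}$, and finitely many steps give \eqref{eq:eik}.

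Take $\chi_a\in C_c^\infty((\bar c_a-2d,\bar c_a+2d))$ equal to $1$ near $[\bar c_a-d,\bar c_a+d]$. Let $\chi_0$ be smooth, with $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$. We define
\[
 \tilde r=r+\chi_0(r/R_1)\sum_{a}\chi_a(r/t)(\bar c_a\varphi_a-r),\qquad y=\tilde r\,\widehat x,\qquad \mathbf n=\nabla\tilde r/|\nabla\tilde r| .
\]
We fix $R_1$ so large that $x\mapsto y$ is a diffeomorphism for each $t$, with $\partial(y-x)$ uniformly small. For a large fixed $t_0$, on the disjoint regions
\[
 \mathcal C_a=\{t\ge t_0,\ |r/t-\bar c_a|\le d\}
\]
we have $\tilde r=\bar c_a\varphi_a$. There we put $q_a=t-\varphi_a$ and $T_a=\nabla+\nabla\varphi_a\,\partial_t$.

Let $V$ be one of the four fields $t\partial_t+y\cdot\nabla_y$ and $(e_k\times y)\cdot\nabla_y$, taken in the coordinates $(t,y)$. For the dilation we set $J=0$ and $\gamma_Z=1$. For the rotations we set $Jw=-e_k\times w$ and $\gamma_Z=0$. Let $O(t,x)$ be the rotation about $\widehat x\times\mathbf n$ which takes $\widehat x$ to $\mathbf n$. It is a smooth function of $(\widehat x,\mathbf n)$, and $O=I$ outside $\mathcal Z$. Our fields are
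\[
 Z=O(V+J)O^{-1}=V+M .
\]
Denote by $Z^0$ the corresponding flat field, obtained for $y=x$ and $O=I$. Then
\begin{equation}\label{eq:Z}
 Z-Z^0=\zeta\cdot\nabla+M',\qquad \zeta\in S^{1-\sigma}(\R^3\text{-valued}),\quad M'\in S^{-\sigma},
\end{equation}
where $\zeta$ and the matrix $M'$ are supported in $\mathcal Z$. Let $\pi_1=\mathbf n\otimes\mathbf n$ and $\pi_2=I-\pi_1$. Since $V+J$ commutes with $\widehat x\otimes\widehat x$, and $q_a=t-|y|/\bar c_a$ on $\mathcal C_a$, we have
\begin{equation}\label{eq:inv}
 [Z,\pi_a]=0,\qquad [Z,q_a]=\gamma_Zq_a\quad\text{on }\mathcal C_a .
\end{equation}

A \emph{word} is an operator $\Gamma=\partial^\beta Z_1\cdots Z_j$. Its \emph{weight} is $|\Gamma|=|\beta|+3j$ and its \emph{rank} is $\#\Gamma=j$. It is \emph{pure} if $\partial^\beta$ is a power of $\partial_t$. We write
\[
 |Dw|=|\partial w|+(t+r)^{-1}|w| ,
\]
so that $\|Dw\|\lesssim\|\partial w\|$ by Hardy's inequality. The commutator $[Z,\partial]$ is a combination of derivatives with coefficients in $S^0$, plus a function in $S^{-1}$ supported in $\mathcal Z$. This leads to the following rule, used tacitly below. Take a product of derivatives and of $j$ fields $Z$, in any order, of total weight $k+1$ and containing at least one derivative. Applied to $w$, it is bounded pointwise by $C\sum|D\Gamma w|$, summed over $|\Gamma|\le k$ and $\#\Gamma\le j$.

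For a second order operator $K$, let $K_{(a)}=\frac12[[K,q_a],q_a]$ on $\mathcal C_a$. This is its principal part evaluated at $dq_a$. We define $\mathcal K$ as the class of matrix operators
\[
 K=\sum_{i,j=0}^3K^{ij}\partial_i\partial_j+\sum_{i=0}^3K^i\partial_i+\underline K,\qquad
 K^{ij}\in S^{-\sigma},\quad K^i\in S^{-1-\sigma},\quad \underline K\in S^{-2-\sigma},
\]
such that $\underline K$ is supported in $\mathcal Z$ and
\begin{equation}\label{eq:cone}
 K_{(a)}\pi_a\in S^{-1-\sigma}\quad\text{on }\mathcal C_a,\qquad a=1,2 .
\end{equation}

\begin{lemma}\label{lem:comm}
For each word $\Gamma$ we have a finite expansion
\begin{equation}\label{eq:comm}
 P\Gamma=\widetilde\Gamma P+\sum K\Gamma',\qquad K\in\mathcal K,\quad |\Gamma'|<|\Gamma|,\quad\#\Gamma'\le\#\Gamma,
\end{equation}
where $\widetilde\Gamma$ arises from $\Gamma$ by replacing each $Z$ with $Z+2\gamma_Z$. If $\Gamma$ is pure, then $|\Gamma'|\le|\Gamma|-3$ and $\#\Gamma'<\#\Gamma$.
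\end{lemma}

\begin{proof}
We claim that $[P,Z]-2\gamma_ZP$, $[P,\partial]$, $[Z,K]$ and $[\partial,K]$ belong to $\mathcal K$ if $K\in\mathcal K$. As $[P,\partial_t]=0$, the lemma then follows by induction.

Because $V$ is scalar, all these operators have order two. The limit operator satisfies $[P_\infty,Z^0]=2\gamma_ZP_\infty$. The conditions on the coefficients thus follow from (1) and \eqref{eq:Z}. Zero order terms come only from $\underline K$ and from derivatives of $M'$, so they are supported in $\mathcal Z$.

It remains to check \eqref{eq:cone}. For the commutators with $\partial$, the whole principal part lies in $S^{-1-\sigma}$. For any second order $K$, the Jacobi identity and \eqref{eq:inv} give
\[
 [Z,K]_{(a)}\pi_a=[Z,K_{(a)}\pi_a]-2\gamma_ZK_{(a)}\pi_a .
\]
So \eqref{eq:cone} is inherited by $[Z,K]$. Finally, $P$ itself satisfies \eqref{eq:cone}, since $P_{(a)}\pi_a=(1-c_a^2|\nabla\varphi_a|^2)\pi_a$ and \eqref{eq:eik} holds.
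\end{proof}

\subsection{Weighted estimates}

Let $w$ be smooth and compactly supported in $x$. All norms below are taken at a fixed time. We set
\[
 A(w)=\|\partial w\|+\|\partial^2w\|+\sum_Z\|\partial Zw\|+t\|Pw\|,\qquad
 \mathcal S_a=\mathcal C_a\cap\{|q_a|\le t^{1/2}\}.
\]

\begin{lemma}\label{lem:KS}
For $a=1,2$ and $K\in\mathcal K$ we have
\begin{gather}
 \|\partial^2w\|_{L^2(\R^3\setminus(\mathcal C_1\cup\mathcal C_2))}+\|\partial w\|_{-1}\lesssim t^{-1}A(w),\label{eq:KS1}\\
 \big\|t^{-1}|q_a||\partial^2w|+|(I-\pi_a)\partial^2w|+|T_a\partial w|\big\|_{L^2(\mathcal C_a)}\lesssim t^{-1}A(w),\label{eq:KS2}\\
 \|Kw\|_\sigma\lesssim t^{-1}A(w),\qquad\|\partial w\|_{-\sigma}\lesssim t^{-\sigma}A(w),\label{eq:KS3}\\
 \big\||(I-\pi_a)\partial_tw|+|T_aw|\big\|_{L^2(\mathcal S_a)}\lesssim t^{-1/4}A(w),\label{eq:KS4}\\
 t\|Dw\|_{L^\infty}\lesssim A(w)+A(\nabla w)+\sum_{|\Gamma|\le7}\|\partial\Gamma w\|.\label{eq:KS5}
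\end{gather}
\end{lemma}

\begin{proof}
For bounded $t$ these estimates follow from the inequalities of Hardy and Sobolev. So let $t$ be large.

1) Let $\chi(t,x)$ be a cutoff at scale $\delta t$, equal to $1$ for $r\le\delta t$ and supported in $r\le2\delta t$. For small $\delta$ this region does not meet $\mathcal Z$. Corollary \ref{cor:H2} for $\chi w$ and Hardy's inequality give
\[
 \|\chi\nabla^2w\|\le C\|\chi\partial_t^2w\|+C\|Pw\|+C_\delta t^{-1}\|\nabla w\| ,
\]
with $C$ independent of $\delta$. Using the dilation $Z=t\partial_t+x\cdot\nabla$, on the support of $\chi$ we get
\[
 |\partial_t\partial w|\le t^{-1}|Z\partial w|+2\delta\,|\nabla\partial w| .
\]
We fix $\delta$ so small that the last term can be absorbed. Then $\|\chi\partial^2w\|\lesssim t^{-1}A(w)$. Hardy's inequality for $\chi\partial w$ yields the bound on $\|\partial w\|_{-1}$.

2) Let $r\ge\delta t$. In the coordinates $(t,y)$ we have $\nabla_yf=-t|y|^{-2}y\,\partial_tf+O(|y|^{-1}\sum|Vf|)$ for any $f$. In the coordinates $(t,x)$ this reads
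\begin{equation}\label{eq:grad}
 \nabla f=-\xi\,\partial_tf+O\Big(t^{-1}\sum_V|Vf|\Big),\qquad \xi=\frac{t\,\nabla\tilde r}{\tilde r-t\partial_t\tilde r}.
\end{equation}
The vector $\xi$ is parallel to $\mathbf n$, and $|\xi|=t/r+O(t^{-\sigma})$. Put $\mathcal R=|Dw|+\sum_Z|DZw|$, and apply \eqref{eq:grad} to $\partial w$. We see that each second derivative of $w$ is a bounded scalar multiple of $\partial_t^2w$, up to $O(t^{-1}\mathcal R)$. More precisely,
\[
 Pw=\sum_a(1-c_a^2|\xi|^2)\,\pi_a\partial_t^2w+O(t^{-1}\mathcal R).
\]
Outside $\mathcal C_a$ we have $|1-c_a^2|\xi|^2|\gtrsim1$. This proves \eqref{eq:KS1} and the bound on $(I-\pi_a)\partial^2w$.

On $\mathcal C_a$ we have $\xi=t\nabla\varphi_a/\varphi_a$. By \eqref{eq:eik}, $1-c_a^2|\xi|^2=1-t^2/\varphi_a^2+O(t^{-1})$, and $|1-t^2/\varphi_a^2|\eqsim|q_a|/t$. This gives the bound on $q_a\partial^2w$. Since $\xi-\nabla\varphi_a=O(|q_a|/t)$, the bound on $T_a\partial w$ now follows from \eqref{eq:grad}.

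3) On $\mathcal C_a$ the principal part of $Kw$ equals $K_{(a)}\partial_t^2w+O(r^{-\sigma}|T_a\partial w|)$. By \eqref{eq:cone},
\[
 |K_{(a)}\partial_t^2w|\lesssim r^{-1-\sigma}|\partial^2w|+r^{-\sigma}|(I-\pi_a)\partial^2w| .
\]
Also, $\|\underline Kw\|_\sigma\lesssim t^{-1}\|\nabla w\|$. So the first estimate in \eqref{eq:KS3} follows from \eqref{eq:KS1} and \eqref{eq:KS2}. The second one follows from \eqref{eq:KS1} by interpolation.

4) Let $f$ be $(I-\pi_a)\partial_tw$ or $T_aw$. By \eqref{eq:KS2}, $|f|+t|\nabla f|$ is $O(A(w))$ in $L^2(\mathcal C_a)$. A ray from the origin meets $\mathcal C_a$ in an interval $I$ of length $2dt$, on which
\[
 \sup_I|f|^2\lesssim t^{-1}\int_I\big(|f|^2+t^2|\partial_rf|^2\big)dr .
\]
It meets $\mathcal S_a$ in an interval of length $O(t^{1/2})$. This proves \eqref{eq:KS4}.

5) We have $\|w\|_{L^\infty}\lesssim\|\nabla w\|_{H^1}$. The same inequality for $\chi\partial w$ and step 1) give \eqref{eq:KS5} for $r\le\delta t$. For $r\ge\delta t$ we apply to $f=\partial w$ the Sobolev inequality $|y||f(y)|\lesssim\sum_{|\alpha|\le2}\|\Omega^\alpha f\|_{H^1}$, where $\Omega$ stands for the three rotations $V=Z-M$.
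\end{proof}

\section{Global existence}

We assume (1)--(3) and move the initial time to $t=1$. The local theory \cite{HKM} provides a unique smooth solution of \eqref{eq:NL}. It is compactly supported in $x$ and can be continued as long as $\|\partial u\|_{H^{23}}$ remains small. Summing over repeated spatial indices, we write the equation as
\[
 Pu=F:=\rho^{-1}h^{jk}\partial_j\partial_ku+F_0(x,\nabla u).
\]
Here $h=\partial_G^2W(x,\nabla u)-\partial_G^2W(x,0)$, so that $(h^{jk})^T=h^{kj}$. The function $F_0$ vanishes to second order at $\nabla u=0$ and lies in $S^{-1-\sigma}$ with respect to $x$. We define
\[
 E_{k,j}(t)=\sum_{|\Gamma|\le k,\ \#\Gamma\le j}\|\partial\Gamma u(t)\|,\qquad E_k=E_{k,\infty},\qquad
 b(t)=\sum_{|\Gamma|\le16}\|D\Gamma u(t)\|_{L^\infty}.
\]
Expressing time derivatives through the equation, we get $E_{32}(1)+b(1)\lesssim\epsilon$. We work on an interval $[1,T)$ on which
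\begin{equation}\label{eq:boot}
 b(t)\le\epsilon^{1/2}/t .
\end{equation}
The constants below do not depend on $T$ or on the data, and $\epsilon$ is small.

Let $P_hv=Pv-\rho^{-1}\partial_j(h^{jk}\partial_kv)$. The associated energy
\[
 \mathcal E_h(v)=\int\big(\rho|\partial_tv|^2+Lv\cdot v+h^{jk}\partial_kv\cdot\partial_jv\big)dx
\]
is comparable to $\|\partial v\|^2$ and satisfies
\begin{equation}\label{eq:en}
 \tfrac d{dt}\mathcal E_h(v)=2\int\rho\,P_hv\cdot\partial_tv\,dx+O(b\|\partial v\|^2).
\end{equation}
We write $\mathcal E_0$ for the energy with $h=0$, for which there is no error term.

Let $|\Gamma|\le32$ and expand $\widetilde\Gamma F$. Apart from $\rho^{-1}h^{jk}\partial_j\partial_k\Gamma u$, each term is bounded by a product of at least two factors $|D\Gamma_iu|$. Here $|\Gamma_i|\le|\Gamma|$, $\#\Gamma_i\le\#\Gamma$ and $\sum|\Gamma_i|\le|\Gamma|+1$. At most one factor has weight above $16$. Hence
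\begin{equation}\label{eq:F}
 \big|\widetilde\Gamma F-\rho^{-1}\partial_j(h^{jk}\partial_k\Gamma u)\big|
 \lesssim b\sum_{|\Gamma'|\le|\Gamma|,\ \#\Gamma'\le\#\Gamma}|D\Gamma'u| .
\end{equation}
In particular, $t\|\widetilde\Gamma F\|\lesssim E_{|\Gamma|+1,\#\Gamma}$ for $|\Gamma|\le31$. By \eqref{eq:comm}, \eqref{eq:KS3} and induction on $|\Gamma|$ we deduce the first of the estimates
\begin{equation}\label{eq:A}
 A(\Gamma u)\lesssim E_{|\Gamma|+3,\#\Gamma+1}\quad(|\Gamma|\le29),\qquad
 t\|D\Gamma u\|_{L^\infty}\lesssim E_{|\Gamma|+7}\quad(|\Gamma|\le25).
\end{equation}
The second one then follows from \eqref{eq:KS5}. It implies $b\lesssim t^{-1}E_{23}$.

\subsection{The highest energy}

The next bound is where we use Theorem \ref{thm:lin}. It does not require the null condition.

\begin{proposition}\label{pro:top}
Under \eqref{eq:boot} we have $E_{32}(t)\lesssim\epsilon\,t^{\sigma/4}$.
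\end{proposition}

\begin{proof}
For $0\le j\le10$ we set
\[
 X_j(t)=\sup_{[1,t]}E_{32,j},\qquad
 Y_j(t)=\sum_{|\Gamma|\le31,\ \#\Gamma\le j}\|D\Gamma u\|_{L^2([1,t];L^2_{-1})},
\]
and $X_{-1}=Y_{-1}=0$.

1) We first reduce to pure words. Let $k\le32$ and $\gamma\le0$. With all sums restricted to $|\Gamma|\le k$, we claim that
\begin{equation}\label{eq:pure}
 \sum_{\#\Gamma\le j}\|\partial\Gamma u\|_\gamma\lesssim
 \sum_{\Gamma\text{ pure},\ \#\Gamma\le j}\|\partial\Gamma u\|_\gamma+\sum_{\#\Gamma<j}\|D\Gamma u\|_\gamma+b\,E_{k,j}.
\end{equation}
The functions on the left have the form $\nabla^p\Gamma_0u$, with $\Gamma_0$ pure and $p+|\Gamma_0|\le k+1$. Those with $p\le1$ occur on the right. For $p\ge2$ we use \eqref{eq:ell} and
\[
 H\Gamma_0u=-\partial_t^2\Gamma_0u+\widetilde\Gamma_0F+\sum K\Gamma'u .
\]
After at most $p-2$ spatial derivatives, the first term is of the same form with a smaller $p$. The second one is $O(bE_{k,j})$ by \eqref{eq:F}. The third has rank less than $j$. Induction on $p$ gives \eqref{eq:pure}.

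2) Let $\Gamma$ be pure with $|\Gamma|\le31$ and $\#\Gamma\le j$. By \eqref{eq:comm}, \eqref{eq:KS3}, \eqref{eq:F} and \eqref{eq:A}, we have $\|P\Gamma u\|\lesssim t^{-1}E_{32,j}$. So \eqref{eq:LED} bounds $\partial\Gamma u$ in $L^2([1,t];L^2_{-1})$ by $C\epsilon+CX_j\log t$. For every word in $Y_j$ we also have $\|(t+r)^{-1}\Gamma u\|_{-1}\lesssim t^{-1}X_j$. Using \eqref{eq:pure} with $\gamma=-1$ and induction on $j$, we obtain
\begin{equation}\label{eq:Y}
 Y_j(t)\lesssim(1+\log t)(\epsilon+X_j(t)).
\end{equation}

3) Let $\Gamma$ be pure with $|\Gamma|\le32$ and $\#\Gamma\le j$, and put $v=\Gamma u$. By \eqref{eq:comm} and \eqref{eq:F},
\[
 \|P_hv-\Lambda\|\lesssim bE_{32,j},\qquad \Lambda=\sum K\Gamma'u,\qquad|\Gamma'|\le29,\quad\#\Gamma'<j .
\]
We split $\Lambda=\Lambda_1+\Lambda_2$ with $\Lambda_1=\mathbf 1_{B_R}\Lambda$, for a large $R$ to be chosen. Estimates \eqref{eq:KS3} and \eqref{eq:A} give
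\[
 \|\Lambda_2\|\le CR^{-\sigma}t^{-1}E_{32,j},
\]
where $C$ does not depend on $R$.

Since $|\Gamma'|+2\le31$, both $\Lambda_1$ and $\partial_t\Lambda_1$ are bounded in $L^2([1,t];L^2_1)$ by $C_RY_{j-1}(t)$. Let $v_1$ solve $Pv_1=\Lambda_1$ with zero data at $t=1$. We apply \eqref{eq:LED} to $v_1$ and $\partial_tv_1$, and then \eqref{eq:ell} to $Hv_1=\Lambda_1-\partial_t^2v_1$. This yields
\[
 \sup_{[1,t]}\big(\|\partial v_1\|+\|\nabla^2v_1\|\big)\le C_R(\epsilon+Y_{j-1}(t)).
\]
The difference $v-v_1$ satisfies
\[
 \|P_h(v-v_1)\|\lesssim\|\Lambda_2\|+b\big(E_{32,j}+\|\nabla v_1\|+\|\nabla^2v_1\|\big).
\]
We insert this in \eqref{eq:en} and use \eqref{eq:boot} and \eqref{eq:Y}. Then we pass to all words by \eqref{eq:pure} with $\gamma=0$, absorbing its last term. The result is
\[
 X_j(t)\le C_0(R^{-\sigma}+\epsilon^{1/2})\int_1^tX_j(t')\frac{dt'}{t'}+C_R(1+\log t)^2(\epsilon+X_{j-1}(t)),
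\]
with $C_0$ independent of $R$. We fix $R$ and $\epsilon_0$ so that $C_0(R^{-\sigma}+\epsilon_0^{1/2})\le\sigma/8$. Gronwall's inequality and induction on $j$ give $X_j(t)\lesssim\epsilon\,t^{\sigma/8}(1+\log t)^{3j+3}$.
\end{proof}

\subsection{The null condition}

\begin{lemma}\label{lem:null}
Assume \eqref{eq:null} and \eqref{eq:boot}. For $|\Gamma|\le23$ and all smooth $w$ with compact support in $x$,
\[
 \Big|\int\rho\,\widetilde\Gamma F\cdot\partial_tw\,dx\Big|\lesssim t^{-1-\sigma}E_{32}^2\,A(w).
\]
\end{lemma}

\begin{proof}
1) We call a constant trilinear form $\Theta$ on matrices \emph{null} if $\Theta(\eta\otimes\xi,\eta'\otimes\xi,\eta''\otimes\xi)=0$ whenever $\eta,\eta',\eta''$ are all parallel to $\xi$ or all orthogonal to $\xi$. Put
\[
 Q_\Theta(w_1,w_2)^i=\Theta^{ijk}_{lmn}\,\partial_l\partial_mw_1^j\,\partial_nw_2^k .
\]
By \eqref{eq:null} and polarization, $\Theta=\rho_\infty^{-1}\partial_G^3W_\infty(0)$ is null. By (1) and (3), $F-Q_\Theta(u,u)$ consists of cubic terms and of quadratic terms with coefficients in $S^{-\sigma}$.

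The null forms constitute a linear space which is invariant under rotations. Therefore
\[
 Z^0Q_\Theta(w_1,w_2)=Q_\Theta(Z^0w_1,w_2)+Q_\Theta(w_1,Z^0w_2)+Q_{\Theta'}(w_1,w_2)
\]
with another null form $\Theta'$. By \eqref{eq:Z}, the same holds for $Z$, up to terms whose coefficients carry a factor in $S^{-\sigma}$. So $\widetilde\Gamma F$ is a finite sum of terms $Q_{\Theta'}(\Gamma_1u,\Gamma_2u)$, with $\Theta'$ null and $|\Gamma_i|\le23$, plus a remainder bounded by
\[
 C(\bra x^{-\sigma}+b)\,b\sum_{|\Gamma'|\le24}|D\Gamma'u| .
\]
The contribution of the remainder is acceptable by \eqref{eq:KS3}, \eqref{eq:boot} and $b\lesssim t^{-1}E_{23}$.

2) Let $w_i=\Gamma_iu$. By \eqref{eq:A},
\[
 t\|\partial^2w_1\|_{L^\infty}+t\|\partial w_2\|_{L^\infty}+A(w_1)+A(w_2)\lesssim E_{32}.
\]
Outside $\mathcal S_1\cup\mathcal S_2$, the $L^2$ norm of $\partial^2w_1$ is $O(t^{-1/2}E_{32})$ by \eqref{eq:KS1} and \eqref{eq:KS2}. This region thus contributes $O(t^{-3/2}E_{32}^2A(w))$.

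On $\mathcal S_a$ we replace the three factors $\partial_l\partial_mw_1$, $\partial_nw_2$ and $\partial_tw$ by
\[
 \partial_l\varphi_a\,\partial_m\varphi_a\,\pi_a\partial_t^2w_1,\qquad
 -\partial_n\varphi_a\,\pi_a\partial_tw_2,\qquad \pi_a\partial_tw .
\]
The resulting product vanishes, because $\Theta'$ is null and $\nabla\varphi_a\parallel\mathbf n$. By \eqref{eq:KS2} and \eqref{eq:KS4}, the three errors are bounded in $L^2(\mathcal S_a)$ by $Ct^{-1/4}$ times $A(w_1)$, $A(w_2)$ and $A(w)$, respectively. In each error term, at least one of the other two factors involves $w_1$ or $w_2$. We estimate that factor in $L^\infty$ and the remaining one in $L^2$. We get $O(t^{-5/4}E_{32}^2A(w))$, which suffices as $\sigma<1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NL}]
1) Assume \eqref{eq:boot} and let $|\Gamma|\le23$. For the sum $\Lambda=\sum K\Gamma'u$ in \eqref{eq:comm}, estimates \eqref{eq:KS3} and \eqref{eq:A} and Proposition \ref{pro:top} give
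\begin{equation}\label{eq:low}
 \int|\Lambda||\partial_t\Gamma u|\,dx\le\|\Lambda\|_\sigma\|\partial\Gamma u\|_{-\sigma}
 \lesssim t^{-1-\sigma}E_{32}^2\lesssim\epsilon^2t^{-1-\sigma/2}.
\end{equation}
Let $\mathcal E=\sum_{|\Gamma|\le23}\mathcal E_h(\Gamma u)\eqsim E_{23}^2$. From \eqref{eq:en}, \eqref{eq:F}, \eqref{eq:low} and $b\lesssim t^{-1}E_{23}$ we obtain
\[
 \mathcal E'\le Ct^{-1}\mathcal E^{3/2}+C\epsilon^2t^{-1-\sigma/2}.
\]
Hence $E_{23}\lesssim\epsilon$ as long as $\epsilon\log t$ is below a fixed small constant. Then $b\lesssim\epsilon/t$, which improves \eqref{eq:boot}. The continuity argument proves (i).

2) Under the null condition we use $\mathcal E_0$ instead. Lemma \ref{lem:null} with $w=\Gamma u$ and \eqref{eq:low} yield
\[
 \big|\tfrac d{dt}\mathcal E_0(\Gamma u)\big|\lesssim t^{-1-\sigma}(E_{32}^2+E_{32}^3)\lesssim\epsilon^2t^{-1-\sigma/4},\qquad|\Gamma|\le23 .
\]
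So $E_{23}\lesssim\epsilon$ and $b\lesssim\epsilon/t$ on all of $[1,T)$. Again \eqref{eq:boot} is improved. The solution is thus global and satisfies the bounds in (ii).

3) For $T\ge1$ let $w=w^T$ solve $Pw=0$, with the same Cauchy data as $u$ at time $T$. We apply \eqref{eq:LED} to $w$ and $\partial_tw$ and use \eqref{eq:ell}. This shows that $Dw$ and $\partial^2w$ are $O(\epsilon)$ in $L^\infty L^2\cap L^2L^2_{-1}$ on $[T,\infty)$.

At time $T$, the functions $\partial Zw$ and $\partial Zu$ can differ only by $T\partial_t^2(w-u)=-TF$. Hence $\|\partial Zw(T)\|\lesssim\epsilon$. We have $PZw=Kw$ for some $K\in\mathcal K$, and we split this source at $r=R$. By \eqref{eq:LED} and \eqref{eq:KS3},
\[
 A(w)(t)\le C_R\,\epsilon+CR^{-\sigma}\int_T^tA(w)(t')\frac{dt'}{t'} .
\]
For a large fixed $R$ this gives $A(w)\lesssim\epsilon\,t^{\sigma/4}$, uniformly in $T$.

Lemma \ref{lem:null} with $\Gamma=I$ now yields $|\frac d{dt}\mathcal E_0(u-w^T)|\lesssim\epsilon^3t^{-1-\sigma/4}$. Therefore
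\[
 \sup_{t\ge T}\|\partial(u-w^T)(t)\|\lesssim\epsilon^{3/2}T^{-\sigma/8}.
\]
Since the linear flow conserves $\mathcal E_0$, the solutions $w^T$ converge in the energy norm as $T\to\infty$. Their limit is the required $u_+$.
\end{proof}

\end{document}
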